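\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\RR}{\mathbb R}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title{Resolving group actions on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every continuous action of a finite group on a three-manifold, and more generally every proper action of a discrete group, is obtained from a unique smooth action by collapsing an invariant cellular decomposition.
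\end{abstract}

\section{Introduction}

Finite groups can act wildly on three-manifolds. Bing \cite{Bi52} made an involution of $S^3$ which is not conjugate to a smooth one by starting from a linear reflection and collapsing an invariant family of cellular sets; see \cite{MZ,Bi64} for further examples. Pardon \cite{Par} proved that smooth actions are uniformly dense among the continuous actions of a finite group on a smooth three-manifold. His theorem does not compare the approximating actions with one another, so it allows them to become ever more complicated as the approximation improves.

We show here that all good enough approximations are conjugate, and that every wild action arises in the way Bing's does. We allow any proper continuous action $\varphi:G\acts M$ of a discrete group, and $M$ may be non-compact.

Fix a $\varphi$-invariant metric $d$ inducing the topology of $M$ \cite{Pal2}. A \emph{gauge} is an invariant continuous function $\varepsilon:M\to(0,\infty)$. A map $h$ is \emph{$\varepsilon$-small} if $d(hx,x)<\varepsilon(x)$ for all $x$, and an action $\psi$ is \emph{$\varepsilon$-close} to $\varphi$ if $d(\psi(g)x,\varphi(g)x)<\varepsilon(x)$ for all $g$ and $x$. Uniform limits are taken in this sense; for finite $G$ this is the strong $C^0$ topology used in \cite{Par}. A set is \emph{cellular} if it is the intersection of a sequence of closed three-balls, each in the interior of the one before. A \emph{resolution} of $\varphi$ is a smooth action $\psi:G\acts N$ on a three-manifold together with a proper equivariant surjection $f:N\to M$ whose fibers are cellular.

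\begin{theorem}\label{main}
Every proper continuous action $\varphi:G\acts M$ of a discrete group on a smooth three-manifold has a unique resolution. More precisely, let $\varepsilon$ be a gauge.
\begin{enumerate}
\item[(i)] There are a smooth action $\psi:G\acts M$ and an $\varepsilon$-small resolution $f:(M,\psi)\to(M,\varphi)$ which is one-to-one over the points with trivial stabilizer. The action $\varphi$ is a uniform limit of conjugates of the single action $\psi$ by diffeomorphisms. If $\varphi$ is smooth on an invariant neighborhood of a closed invariant set $K$, we can arrange that near $K$ the map $f$ is the identity and that $\psi$ and these conjugates equal $\varphi$.
\item[(ii)] For any two resolutions $f_i:N_i\to M$ there is an equivariant diffeomorphism $h:N_1\to N_2$ with $d(f_2h,f_1)<\varepsilon\circ f_1$.
\end{enumerate}
\end{theorem}

Both parts come from the following rigidity theorem.

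\begin{theorem}\label{rigidity}
Let $\varphi$ be as above. For every gauge $\varepsilon$ there is a gauge $\delta$ such that any two smooth actions which are $\delta$-close to $\varphi$ are conjugate by an $\varepsilon$-small diffeomorphism.
\end{theorem}

\begin{corollary}\label{geometric}
Every continuous action of a finite group on a closed spherical or hyperbolic three-manifold is resolved by an isometric action, and is a uniform limit of conjugates of that action.
\end{corollary}

\begin{corollary}\label{components}
For $G$ finite and $M$ closed, the space $\Hom(G,\Homeo(M))$ is locally path connected, and $\pi_0\Hom(G,\Diff(M))\to\pi_0\Hom(G,\Homeo(M))$ is a bijection.
\end{corollary}

Besides \cite{Par}, whose main theorem we use, the closest earlier work is that of Craggs \cite{Cr1}, who proved that the space of involutions of $S^3$ fixing two-spheres is path connected and locally path connected. Palais \cite{Pal1} proved that actions on a compact manifold which are close in the $C^1$ topology are conjugate. The notion of resolution, and the form of the uniqueness statement, are borrowed from the theory of homology manifolds \cite{Qui}.

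\begin{remark}
Theorem \ref{rigidity} fails in every dimension $n\geq4$, even when $\varphi$ is linear. There are smooth cyclic actions on $S^n$ fixing a knotted $S^{n-2}$ \cite{Gif}. Such an action may be conjugated to be linear on a hemisphere centered at a fixed point, and its conjugates by conformal dilations then converge uniformly to a linear action. For $n=3$, the same argument shows that Theorem \ref{rigidity} contains the Smith conjecture.
\end{remark}

\begin{remark}
It is natural to expect that the inclusion in Corollary \ref{components} is a weak homotopy equivalence. We do not prove this; it would follow from a version of Theorem \ref{rigidity} with parameters.
\end{remark}

The proof of Theorem \ref{rigidity} takes two smooth actions $\psi,\theta$ close to $\varphi$ and conjugates $\psi$ until it equals $\theta$. As in \cite{Par}, we treat the reflection locus, the free locus, and a one-dimensional remainder separately. The first two steps localize Craggs' argument and apply the deformation theorem of Edwards--Kirby. After them, $\psi$ and $\theta$ differ only inside a thin neighborhood $Z$ of a possibly wild graph.

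The main step is to get rid of $Z$. We observe that $Z$ may be compressed in either direction: adding a two-handle costs nothing, and cutting a one-handle can be achieved by a conjugation, thanks to the equivariant Dehn lemma. Compressing as far as possible inside small invariant balls centered on the graph breaks $Z$ into small pieces. Further compressions turn these pieces into balls, on which both actions are linear. The idea of simplifying a neighborhood of a wild set by compressions in both directions goes back to McMillan \cite{McM}.

\begin{convention}
Manifolds are Hausdorff and second countable, and actions are proper. Invariance refers to $\varphi$ unless another action is named. A set $S$ is $\varepsilon$-small if its diameter is less than $\varepsilon(x)$ for all $x\in S$. After decreasing it, we may assume that a gauge $\varepsilon$ is $\frac12$-Lipschitz and that the closed ball of radius $3\varepsilon(x)$ about each $x$ is compact.

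A statement about actions \emph{close to $\varphi$} asserts that it holds for $\delta$-close actions, for some gauge $\delta$ depending only on data fixed beforehand. If it produces a \emph{small} map or set, this means $\varepsilon$-small for any $\varepsilon$ prescribed before $\delta$ is chosen. Requirements on $\delta$ over a locally finite family of compact subsets of $M/G$ can be met simultaneously. Since $\varphi$ acts by isometries, a small conjugate of a close action is close.
\end{convention}

\section{Tools from three-manifold topology}

This section records the results we quote, with some direct consequences.

\subsection{Small homeomorphisms}

\begin{theorem}[Moise \cite{Moi}, Bing \cite{Bi59}]\label{moise}
Topological three-manifolds admit smooth structures, and homeomorphisms of smooth three-manifolds-with-boundary can be approximated by diffeomorphisms in the strong $C^0$ topology. Both statements hold relative to a closed set near which the conclusion already holds.\qed
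\end{theorem}

\begin{lemma}\label{extend}
Let $K\subseteq O\subseteq M$ with $K$ compact and $O$ open, let $C'$ be a neighborhood of a closed set $C$, and let $\varepsilon>0$. There is $\delta>0$ with the following property. If a smooth embedding $e:O\to M$ moves points less than $\delta$ and is the identity on $O\cap C'$, then some diffeomorphism $h$, compactly supported in $O$ and moving points less than $\varepsilon$, satisfies $h=e$ on $K$ and $h=\id$ on $C$. The same $\delta$ works for all $\varphi$-translates of $(K,O,C,C')$.
\end{lemma}

\begin{proof}
Edwards--Kirby \cite[Theorem 5.1]{EK} give a topological embedding $e':O\to M$, near the inclusion, which equals $e$ outside a compact set and is the identity near $K\cup(C\cap O)$. Extend $e\circ(e')^{-1}$ by the identity. The result is a homeomorphism with the required properties, and $\delta$ has depended only on the metric space $(M,d)$ and the given subsets. Now apply Theorem \ref{moise}.
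\end{proof}

\begin{theorem}[{Craggs \cite[Theorem 8.2]{Cr2}}]\label{craggs}
Let $Q\subseteq M$ be a topologically embedded closed disk. For every $\varepsilon>0$ there is $\delta>0$ such that, if $j_0,j_1:Q\to M$ are tame embeddings moving points less than $\delta$, then $kj_0=j_1$ for a homeomorphism $k$ of $M$ moving points less than $\varepsilon$.\qed
\end{theorem}

\begin{theorem}[Armentrout \cite{Arm}, Siebenmann \cite{Sie}]\label{cellular}
A proper surjection of three-manifolds with cellular fibers can be approximated by homeomorphisms in the strong $C^0$ topology.\qed
\end{theorem}

\subsection{Smooth actions}

Elements of our groups may reverse orientation. A \emph{disk system} for a smooth action is the orbit of a smooth disk whose translates are pairwise equal or disjoint and whose stabilizer preserves its two sides.

\begin{theorem}[Equivariant loop theorem and Dehn lemma \cite{MY,Edm,JR}]\label{loop}
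Let a finite group act smoothly on an orientable three-manifold-with-boundary $P$.
\begin{enumerate}
\item[(i)] If an invariant subsurface $S\subseteq\partial P$ has a component which is not $\pi_1$-injective in $P$, there is a properly embedded disk system whose boundary curves are essential in $S$.
\item[(ii)] Let $c\subseteq\partial P$ be a simple closed curve, null-homotopic in $P$, whose translates are pairwise equal or disjoint and whose stabilizer preserves its sides. Then the orbit of $c$ is the boundary of a properly embedded disk system.\qed
\end{enumerate}
\end{theorem}

The usual statement of (i) allows the sides of a disk to be exchanged. In that case, replace the disk by the two ends of an invariant product neighborhood.

\begin{theorem}[Dinkelbach--Leeb \cite{DL}]\label{linear}
A smooth action of a finite group on a closed spherical or hyperbolic three-manifold, or on the closed three-ball, is smoothly conjugate to an isometric action. An equivariant diffeomorphism between the boundaries of two orthogonal actions on $B^3$ extends to an equivariant diffeomorphism of the balls.\qed
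\end{theorem}

These are Theorems E and H and \S\S2.2, 2.4 of \cite{DL}; an action on a ball extends to $S^3$ by doubling. The corresponding statements for $B^2$ are classical.

\begin{corollary}\label{relboundary}
Two smooth actions of a finite group on $B^2$ or $B^3$ which agree near the boundary are conjugate by a diffeomorphism which is the identity near the boundary.
\end{corollary}

\begin{proof}
Linearize both actions. The identity of the boundary then extends to a conjugacy, which we adjust using uniqueness of invariant collars.
\end{proof}

\subsection{Continuous actions}

\begin{theorem}[{Smith theory, see \cite[\S4.1]{Par}}]\label{smith}
The fixed set of a homeomorphism $g$ of prime order of a three-manifold is a disjoint union of closed subsets $M^g_{(r)}$, $0\leq r\leq3$, where $M^g_{(r)}$ is a topological $r$-manifold. If $M^g_{(2)}$ is non-empty, then $g$ is an involution which reverses orientation along it.\qed
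\end{theorem}

\begin{theorem}[{Pardon \cite[Theorem 1.1]{Par}}]\label{pardon}
Suppose a finite group acts continuously on a smooth three-manifold, and smoothly near a closed invariant set. Then every uniform neighborhood of the action contains a smooth action which agrees with it near that set.\qed
\end{theorem}

A \emph{colored cover} is a locally finite cover of $M$ by relatively compact open sets $O_a$, where $G$ acts on the indices with finite stabilizers $G_a$ and $\varphi(g)O_a=O_{ga}$, together with an invariant coloring of the indices by $1,2,3,4$ such that distinct sets of one color have disjoint closures. There are colored covers by arbitrarily small sets. Indeed, $M/G$ has dimension at most three, being a countable union of compact sets which embed in $M$. So it has arbitrarily fine covers consisting of four discrete families \cite{Ost}, and we pull these back and split them up using slices. A colored cover can be shrunk to colored covers $O''_a\Subset O'_a\Subset O_a$, and so on.

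\begin{lemma}\label{dense}
For every gauge $\delta$, some smooth action is $\delta$-close to $\varphi$. If $\varphi$ is smooth on an invariant neighborhood of a closed invariant set $K$, this action may be chosen to agree with $\varphi$ on an invariant neighborhood of $K$.
\end{lemma}

\begin{proof}
Take a colored cover with three successive shrinkings. Let $\psi_0=\varphi$, and let $C_0$ be a closed invariant neighborhood of $K$ near which $\varphi$ is smooth. For $c=1,\dots,4$ we construct an action $\psi_c$ close to $\varphi$, a closed $\psi_c$-invariant set $C_c$, and a smooth structure near $C_c$ in which $\psi_c$ is smooth, changing nothing near $C_{c-1}$.

Choose an index $a$ in each orbit of color $c$, and put $U=\psi_{c-1}(G_a)O'_a$. The translates $\psi_{c-1}(g)U$, for $g\in G/G_a$, lie in the disjoint sets $O_{ga}$, so their union is $G\times_{G_a}U$. Work relative to a closed $\psi_{c-1}$-invariant neighborhood of $C_{c-1}$. Use Theorem \ref{moise} to extend the smooth structure over $U$, and Theorem \ref{pardon} to approximate the action of $G_a$ on $U$ by a smooth action $\chi$, with error tending to zero at the frontier of $U$. Fix coset representatives, transport the smooth structure by them, and replace the action on the translates of $U$ by the one induced from $\chi$. This defines $\psi_c$. Explicitly, if $g_1,g_2$ are representatives and $gg_1=g_2k$ with $k\in G_a$, then
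\[
\psi_c(g)\psi_{c-1}(g_1)y=\psi_{c-1}(g_2)\chi(k)y\qquad(y\in U).
\]
The right side is close to $\varphi(g)\psi_{c-1}(g_1)y$, uniformly in $g$ and $g_1$, so $\psi_c$ is close to $\varphi$. Let $C_c$ be the union of $C_{c-1}$ and the sets $\psi_c(G)\overline{O''_a}$. These sets contain the corresponding members of the third shrinking, so $C_4=M$.

Finally, approximate the identity map from the given smooth structure to the new one by a diffeomorphism, relative to $C_0$, and conjugate $\psi_4$ by it.
\end{proof}

\section{Compressing regions}

A \emph{region} for a smooth action is a closed invariant smooth submanifold-with-boundary of codimension zero. Sublevel sets of invariant functions give a region between any closed invariant set and any invariant neighborhood of it. By Sard's theorem, its boundary may be taken transverse to a given surface.

\subsection{For one action}

Let $Z$ be a region and $D$ a disk system with $D\cap\partial Z=\partial D$. To \emph{compress} $Z$ along $D$ is to remove an invariant product neighborhood of $D$ if $D\subseteq Z$, and to add one otherwise, rounding corners. The \emph{complexity} of a compact orientable surface is the sum of $(2-\chi(S))^2$ over its components $S$.

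\begin{lemma}\label{compress}
Let $Z$ and $N$ be regions with transverse boundaries for a smooth action of a finite group, with $N$ compact and orientable. Suppose that
\begin{equation}\label{null}
\text{every loop in $\partial Z\cap N$ is null-homotopic in $N$.}
\end{equation}
Unless $\partial Z\cap N$ consists of disks and spheres, $Z$ can be compressed along a disk system in $\Int N$ so as to lower the complexity of $\partial Z\cap N$. Compression preserves \eqref{null}.
\end{lemma}

\begin{proof}
If some component of $\Sigma=\partial Z\cap N$ is not simply connected, it is not $\pi_1$-injective in $N$. By van Kampen's theorem, $\Sigma$ then fails to be $\pi_1$-injective in $Z\cap N$ or in $N\setminus\Int Z$, and Theorem \ref{loop}(i) supplies a disk system with essential boundary. Perform the surgeries on $\Sigma$ one at a time, writing $m=2-\chi\geq0$ for the affected component. A non-separating curve replaces $m$ by $m-2$. A separating curve splits $m$ as $m_1+m_2$, with both terms positive if the curve is essential. So the first surgery lowers the complexity and the others do not raise it. Loops on the new surface can be pushed off the new disks into $\Sigma$, which gives the last assertion.
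\end{proof}

\subsection{For two actions}

Two smooth actions $\psi,\theta$ \emph{agree off $Z$} if $Z$ is a region for $\theta$ and they coincide outside a closed $\theta$-invariant subset of $\Int Z$. Then $Z$ is also a region for $\psi$.

Throughout this subsection, suppose that $\psi$ and $\theta$ agree off $Z$, and fix a $G$-set $I$ with finite stabilizers. Let $\{U_i\}_{i\in I}$ be a locally finite family of disjoint, relatively compact, orientable, irreducible open sets. Let $N_i\subseteq U_i$ be compact codimension zero submanifolds with boundary transverse to $\partial Z$, such that
\[
\psi(g)U_i=U_{gi},\qquad\theta(g)N_i=N_{gi}.
\]
Write $U=\bigcup U_i$ and $N=\bigcup N_i$.

\begin{lemma}\label{cut}
Let $D\subseteq Z\cap\Int N$ be a disk system for $\theta$ with $D\cap\partial Z=\partial D$, and suppose $Z\cap U_i$ is irreducible whenever $U_i$ meets $D$. There is a diffeomorphism $h$, supported in a compact subset of each such $U_i$ and equal to the identity elsewhere, such that $h\psi h^{-1}$ and $\theta$ agree off the compression of $Z$ along $D$.
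\end{lemma}

\begin{proof}
The two actions coincide on an invariant collar of $\partial Z$. Apply Theorem \ref{loop}(ii) to $\psi(G_i)\acts Z\cap U_i$ and take the orbit. This gives a disk system $D'\subseteq Z\cap U$ for $\psi$ with $\partial D'=\partial D$. After an equivariant isotopy, $D'=D$ in a narrower collar. Corresponding disks have the same stabilizer, so Corollary \ref{relboundary} gives an equivariant diffeomorphism $(D',\psi)\to(D,\theta)$ which is the identity near the boundary. As stabilizers preserve sides, it extends to an equivariant diffeomorphism of product neighborhoods
\[
e:D'\times[-1,1]\to D\times[-1,1]
\]
which is the identity in an invariant collar of $\partial Z$.

Now forget the group and consider each $U_i$ separately. In an irreducible three-manifold, two finite families of disjoint disks with the same boundary are isotopic rel boundary, by the innermost disk argument. Moreover, $\Diff(B^2,\partial B^2)$ is connected and product neighborhoods are unique up to isotopy. Hence $e$ extends to a diffeomorphism $h$ which is compactly supported in each $U_i$ and is the identity outside $Z$ and on the collar. Then $h\psi h^{-1}=\theta$ outside $Z$, on the collar, and on $D\times[-1,1]$.
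\end{proof}

\begin{proposition}\label{simplify}
Suppose that \eqref{null} holds. There are a diffeomorphism $h$, which preserves each $U_i$ and is the identity outside $U$, and a region $Z'$ off which $h\psi h^{-1}$ and $\theta$ agree, such that
\[
Z'\setminus U=Z\setminus U,\qquad\partial Z'\setminus\Int N\subseteq\partial Z,
\]
and every component of $\partial Z'\cap N$ is a disk or a sphere.
\end{proposition}

\begin{proof}
We treat each orbit in $I$ separately, since the changes below take place in disjoint sets. Fix $i$ in the orbit and repeat the following two moves.

First, if any components of $M\setminus\Int Z$ lie in $U_i$, add their orbits to $Z$. There are finitely many such components, and their orbits lie in $U$ because $\theta=\psi$ on them. This move only deletes components of $\partial Z$. Afterwards $Z\cap U_i$ is irreducible: a sphere in its interior bounds a ball in $U_i$, and if that ball met $M\setminus\Int Z$ it would contain a component of it. The same holds for the translates of $U_i$.

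Second, if $\partial Z\cap N_i$ does not consist of disks and spheres, compress $Z$ along the $\theta$-orbit of the disk system given by Lemma \ref{compress}. If the disks lie outside $Z$, then $Z$ grows and the actions still agree off it. If they lie inside, conjugate $\psi$ using Lemma \ref{cut}. The new $\psi$ still satisfies $\psi(g)U_i=U_{gi}$.

Both moves preserve \eqref{null}. The first does not raise the complexity of $\partial Z\cap N_i$ and the second lowers it, so the process stops.
\end{proof}

\section{Proofs of the main results}

\subsection{Reductions and invariant balls}

To prove Theorem \ref{rigidity}, we may assume that $M$ is connected. Indeed, actions close to $\varphi$ permute components as $\varphi$ does. A small conjugacy on one component, for its stabilizer, extends to the orbit of that component by $h(\psi(g)x)=\theta(g)h(x)$, and the extension is small. We may also assume that $\varphi$ is faithful. Its kernel is finite, and acts trivially under any close action by Newman's theorem \cite[III.9]{Bre}, which says that a finite group acting on a connected manifold with sufficiently small orbits acts trivially. \emph{These assumptions remain in force until the end of \S\ref{remainder}.} They imply $M^g_{(3)}=\varnothing$ for all $g$ of prime order.

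\begin{lemma}\label{ball}
Every neighborhood $O$ of a point $x$ contains a neighborhood $O'$ with the following property. For every smooth $\psi$ close to $\varphi$, there is a smooth $\psi(G_x)$-invariant closed ball $B$ with $\varphi(g)O'\subseteq\psi(g)B\subseteq\varphi(g)O$ for all $g\in G$. Only the values of the gauge near $x$ matter.
\end{lemma}

\begin{proof}
In a chart $\RR^3\subseteq O$, choose concentric closed balls $A_0,\dots,A_4$ about $x$ with $\varphi(G_x)A_n\subseteq\Int A_{n+1}$. The same inclusions hold for $\psi$, so there are regions $R_n$ for $\psi(G_x)$ with $A_n\subseteq\Int R_n$ and $R_n\subseteq\Int A_{n+1}$. The surface $\partial R_1$ lies in the simply connected shell $A_2\setminus\Int A_1$, which lies in $N=R_2\setminus\Int R_0$. By Lemma \ref{compress}, we can compress $R_1$ inside $N$ until its boundary consists of spheres.

The component $R$ of the result which contains $A_0$ is invariant, since $\psi(G_x)x\subseteq A_0$. Let $B\subseteq A_3$ be the ball bounded by the outermost sphere of $\partial R$. For $g\in G_x$, the ball $\psi(g)B\subseteq A_4$ contains $R$ and is bounded by a component of $\partial R$, so it equals $B$. Take $O'$ to be a ball smaller than $A_0$. The inclusions hold for all $g$ because $\psi(g^{\pm1})$ is uniformly close to the isometry $\varphi(g^{\pm1})$.
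\end{proof}

By Theorem \ref{linear}, the action on $B$ is smoothly conjugate to a linear one. In particular, it has a fixed point. Thus if $\psi_n$ is smooth and $\delta/n$-close to $\varphi$ and $L\leq G$ is finite, then
\begin{equation}\label{limit}
\text{$y$ is fixed by $\varphi(L)$ if and only if $y=\lim y_n$ with $y_n$ fixed by $\psi_n(L)$ for large $n$.}
\end{equation}

\subsection{The singular set}

\begin{lemma}\label{graph}
There is a closed invariant subset $X\subseteq M$, which is a locally finite complex of dimension at most one on which $G$ acts simplicially, such that the points of $M\setminus X$ with non-trivial stabilizer form a locally finite disjoint union of open two-disks. Each disk $\Delta$ is an open subset of $M^\sigma_{(2)}$ for an involution $\sigma$, its frontier lies in $X$, and its setwise stabilizer is $\{1,\sigma\}$. The disks may be taken arbitrarily small.
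\end{lemma}

\begin{proof}
Let $X_0$ be the union of the sets $M^g_{(0)}$ and $M^g_{(1)}$ for $g$ of prime order. A stabilizer of order greater than two contains an element of prime order preserving local orientation. So, by Theorem \ref{smith}, a non-trivial stabilizer outside $X_0$ is generated by an involution fixing a surface.

We claim that if $x\in M^g_{(1)}$ and $k\in G_x$, then either $k$ fixes a neighborhood of $x$ in $M^g$, or $x$ is isolated in $M^g\cap M^k$. Take smooth $\psi_n$ as in \eqref{limit}, using Lemma \ref{dense}, and balls $O'\subseteq B_n\subseteq O$ as in Lemma \ref{ball}. Here $O'$ is an open ball in which $M^g$ is one-dimensional. By \eqref{limit}, for large $n$ the fixed set $B_n^g$ of $\psi_n(g)$ is a linear subdisk of positive dimension.

A one-dimensional set does not separate $O'$. So a non-fixed point $y$ near $x$ is joined to $\varphi(g)y$ by a path in $O'\setminus M^g$. For large $n$, this path and a short extension join $y$ to $\psi_n(g)y$ while avoiding $B_n^g$. Hence $\psi_n(g)$ is neither trivial nor a reflection on $B_n$, and $B_n^g$ is a diameter. If $M^g\cap M^k$ has a second point in $O'$, then $B_n^{\langle g,k\rangle}$ has positive dimension for large $n$, so it is this diameter. By \eqref{limit}, $k$ then fixes $M^g\cap O'$. This proves the claim.

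It follows that two of the curves making up $X_0$ either coincide near a common point or meet there in an isolated point. Thus $X_0$ is a locally finite graph, and it meets each surface $M^\sigma_{(2)}$ in a subgraph. Graphs in surfaces are tame, and proper actions on graphs and surfaces are triangulable. So $M^\sigma_{(2)}$ has an arbitrarily fine triangulation, invariant under the centralizer of $\sigma$, which contains this subgraph in its $1$-skeleton and in which the stabilizer of each simplex fixes it pointwise. Choose one for each conjugacy class of $\sigma$ and transport it by $G$. Distinct surfaces meet only in $X_0$, so the union $X$ of $X_0$ and all the $1$-skeleta, suitably subdivided, is as required.
\end{proof}

Let $x\in M^\sigma_{(2)}$, and let $B\supseteq O'$ be as in Lemma \ref{ball}, with $O$ small. For $\psi$ close to $\varphi$, the involution $\psi(\sigma)$ of $B$ reverses orientation. It also has more than one fixed point, by Lemma \ref{ball} applied at two points of $O'\cap M^\sigma$. It is therefore a reflection. Fix $X$ as in Lemma \ref{graph}, with each $\Delta$ so small that it lies in such a set $O'$.

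\subsection{Conjugating over the reflection locus}

The following is a local version of the argument in \cite{Cr1}.

\begin{lemma}\label{mirror}
Let $\Delta$ and $\sigma$ be as in Lemma \ref{graph}, and let $K\subseteq\Delta$ be compact. There is a fixed neighborhood $O$ of $K$ such that, for smooth $\psi,\theta$ close to $\varphi$, there is a small smooth embedding $e:O\to M$ with $e\psi(\sigma)y=\theta(\sigma)ey$ whenever $y,\psi(\sigma)y\in O$.
\end{lemma}

\begin{proof}
Enlarge $K$ to a closed disk, and choose a closed disk $Q\subseteq\Delta$ with $K$ in its interior. Let $B_\psi\supseteq\Delta$ be a ball on which $\psi(\sigma)$ is a reflection, and let $F_\psi$ be its fixed disk. Lemma \ref{ball} and compactness of $Q$ give the following.
\begin{itemize}
\item[$(*)$] For each $r>0$ there is $r'>0$ such that, for $\psi$ close to $\varphi$ and all $y\in Q$, the set of points of $F_\psi$ within $r'$ of $y$ is non-empty and lies in the interior of a subdisk of $F_\psi$ within $r$ of $y$.
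\end{itemize}

We first construct a small topological embedding $j_\psi:Q\to F_\psi$. Identify $Q$ with a square and subdivide it into a fine grid. For each vertex $v$, use $(*)$ to choose a disk $E_v\subseteq F_\psi$ whose interior contains all points of $F_\psi$ in a fixed neighborhood of $v$. Take these disks to be disjoint, and close to $v$ compared with the distance from $v$ to the edges not containing it. By $(*)$ at a smaller scale, each edge $vw$ is approximated by a path in $F_\psi$ from $E_v$ to $E_w$, so closely that it misses the other disks and different paths meet only in the interiors of the disks. Extract from this path an arc from $E_v$ to $E_w$ meeting them only in its endpoints, and cone off the endpoints in each $E_v$. This gives a small embedding of the $1$-skeleton.

By $(*)$, the image of the boundary of each cell bounds a small disk in $F_\psi$. The rest of the $1$-skeleton is connected and is not small, so its image misses that disk. The interiors of these disks are thus distinct complementary components of the embedded $1$-skeleton, and we use them to define $j_\psi$.

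Apply $(*)$ with $r<\frac12d(K,\partial Q)$, and let $O_1$ be the $r'$-neighborhood of $K$. When $j_\psi$ is small, each point of $F_\psi\cap O_1$ is joined to $j_\psi(K)$ by a path in $F_\psi$ missing $j_\psi(\partial Q)$. Hence $F_\psi\cap O_1\subseteq j_\psi(\Int Q)$. The same holds for $\theta$, and $O_1$ is independent of how small the embeddings are required to be.

Both embeddings are tame, since they lie in smooth surfaces. Theorem \ref{craggs} gives a small homeomorphism $k$ with $kj_\psi=j_\theta$. Fix a connected open $O_2\Subset O_1$ containing $K$, small enough to lie well inside $B_\psi$ and $B_\theta$. Then $k(O_2\cap F_\psi)=k(O_2)\cap F_\theta$. At each such point, $k$ matches the two local sides of $F_\psi$ with those of $F_\theta$, and the matching is constant along the connected set $j_\psi(\Int Q)$. Every component of $O_2\setminus F_\psi$ is adjacent to $O_2\cap F_\psi$. So, for suitable closed half-balls $B^+_\psi$ and $B^+_\theta$, the map $k$ takes $V=O_2\cap B^+_\psi$ onto a relatively open subset of $B^+_\theta$.

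By Theorem \ref{moise}, approximate $k|_V$ by a diffeomorphism $e$ onto its image. Adjust it very near $F_\psi$ to respect the collars coming from invariant tubular neighborhoods of the fixed disks. Extend it over $\psi(\sigma)V$ by $\theta(\sigma)e\psi(\sigma)$. The result is a small smooth equivariant embedding. Its domain contains $O_2\cap\psi(\sigma)O_2$, which contains a fixed neighborhood $O$ of $K$.
\end{proof}

Call a closed invariant set $C$ \emph{rigid} if, for smooth $\psi,\theta$ close to $\varphi$, there is a small diffeomorphism $h$ with $h\psi(g)h^{-1}=\theta(g)$ on $C$ for all $g$. Theorem \ref{rigidity} says that $M$ is rigid.

\begin{proposition}\label{reflection}
A closed invariant set $C\subseteq M\setminus X$ whose points all have non-trivial stabilizer has a rigid neighborhood.
\end{proposition}

\begin{proof}
Choose a disk $\Delta$ in each orbit meeting $C$, and apply Lemma \ref{mirror} to the compact set $K=C\cap\Delta$. Shrink $O$ to be $\varphi(\sigma)$-invariant, and so that its translates by $G/\langle\sigma\rangle$, for all the chosen disks together, are disjoint and locally finite. Choose $\varphi(\sigma)$-invariant neighborhoods $K_1\Subset K_2\Subset O'\Subset O$ of $K$, with $K_1,K_2$ compact. The embeddings
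\[
e_g=\theta(g)\,e\,\psi(g)^{-1}:\varphi(g)O'\to M
\]
are small, uniformly in $g$, and satisfy $e_{g\sigma}=e_g$. Lemma \ref{extend} gives a small diffeomorphism $h$ which equals $e_g$ on each $\varphi(g)K_2$. If $y\in\varphi(k)K_1$, then $z=h^{-1}y$ lies in $\varphi(k)K_2$ and $\psi(g)z$ lies in $\varphi(gk)K_2$. Hence
\begin{equation}\label{check}
h\psi(g)z=\theta(gk)\,e\,\psi(k)^{-1}z=\theta(g)hz=\theta(g)y.
\end{equation}
So the union of the translates of the sets $K_1$ is rigid.
\end{proof}

\subsection{Conjugating over the free locus}

\begin{proposition}\label{free}
For every invariant open neighborhood $W$ of $X$, the set $M\setminus W$ is rigid.
\end{proposition}

\begin{proof}
By Proposition \ref{reflection}, $M\setminus W$ is contained in $C\cup L$, where $C$ has a rigid neighborhood and $L$ is a closed invariant set on which $G$ acts freely. A fine colored cover expresses $L$ as a union of four closed invariant sets, each a locally finite disjoint union of compact sets freely permuted by $G$. It suffices to show that adding one such set to $C$ preserves the property of having a rigid neighborhood.

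After a small conjugation, $\psi=\theta$ on a fixed neighborhood $C'$ of $C$. Choose closed invariant neighborhoods $C_1,C_2$ of $C$ with $C_1\subseteq\Int C_2$ and $C_2\subseteq\Int C'$. Repeat the preceding proof for the compact sets being added, now with trivial stabilizers and $e=\id$. The maps $e_g=\theta(g)\psi(g)^{-1}$ are the identity on $C'$, so Lemma \ref{extend} allows us to take $h=\id$ on $C_2$. The actions then still agree on $C_1$, and by \eqref{check} they also agree on the translates of the sets $K_1$.
\end{proof}

\subsection{Conjugating over the remainder}\label{remainder}

We need a way to fill in a region $Z$ for an action close to $\varphi$, when the components of $\partial Z$ are small enough. Each component $S$ lies in a small chart $\RR^3$, so it bounds a small compact submanifold $\hat S$, which is irreducible by Alexander's theorem. Since $M$ is not a union of two small sets, $\hat S$ is the only small side of $S$, and any two of the $\hat S$ are nested or disjoint. The maximal ones therefore form a region $\hat Z$ with small components. The complement of $\hat Z$ is connected and misses $\partial Z$. Thus $Z\subseteq\hat Z$ unless $Z\cup\hat Z=M$. We also have $Z\subseteq\hat Z$ whenever the components of $Z$ are small.

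\begin{proposition}\label{break}
For smooth $\psi,\theta$ close to $\varphi$, some conjugate of $\psi$ by a small diffeomorphism agrees with $\theta$ off a region with small components.
\end{proposition}

\begin{proof}
Subdivide $X$ invariantly so that its edges are small. Choose an invariant, locally finite family of disjoint small open neighborhoods $O_v$ of the vertices. Apply Lemma \ref{ball} to $O_v$ to get $O'_v$, and to $O'_v$ to get $O''_v$, taking these to be open and permuted by $\varphi$. The compact sets $\alpha\setminus\bigcup_vO''_v$, for $\alpha$ an edge, are disjoint. Choose an invariant family of disjoint small open neighborhoods $W_\alpha$ of them, and put
\[
W=\bigcup_vO''_v\cup\bigcup_\alpha W_\alpha.
\]
All these choices are independent of $\psi$ and $\theta$.

Apply Proposition \ref{free} to an invariant neighborhood of $X$ whose closure lies in $W$. After a conjugation as small as we like, $\psi$ and $\theta$ agree off a region $Z\subseteq W$, and both are still close to $\varphi$. Lemma \ref{ball} gives closed balls $N_v$ permuted by $\theta$ and open balls $U_v$ permuted by $\psi$, with
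\[
O''_v\subseteq N_v\subseteq O'_v\subseteq U_v\subseteq O_v.
\]
We may choose $\partial Z$ transverse to $\partial N$. Condition \eqref{null} holds because the $N_v$ are balls. Apply Proposition \ref{simplify}. The resulting diffeomorphism is small, since it preserves each $U_v$ and is the identity elsewhere.

Each component of $\partial Z'\setminus\Int N$ lies in a single $W_\alpha$. Since $\partial Z'\cap N$ consists of disks and spheres, it does not join different such components. So every component of $\partial Z'$ lies either in one $N_v$, or in the union of one $W_\alpha$ and the $O_v$ which meet it. In particular, it is small. Both $Z'$ and $\hat Z'$ lie in a thin neighborhood of $X\neq M$, so they do not cover $M$. Hence $Z'\subseteq\hat Z'$, and the actions agree off $\hat Z'$.
\end{proof}

\begin{proposition}\label{finish}
For every gauge $\varepsilon$ there is a gauge $\eta$ with the following property. If smooth actions $\psi,\theta$ are $\eta$-close to $\varphi$ and agree off a region $Z$ with $\eta$-small components, then they are conjugate by an $\varepsilon$-small diffeomorphism.
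\end{proposition}

\begin{proof}
Fix a colored cover $\{O_a\}$ which is very fine compared with $\varepsilon$, and a shrinking $\{O'_a\}$. If $\eta$ is small enough, each orbit of components of $Z$ can be given a color so that every component in the orbit lies in a topological ball inside some $O'_a$ of that color. Indeed, choose such a ball with room to spare for one component, and translate it by $\varphi$.

Write $Z=Z_1\sqcup\dots\sqcup Z_4$ accordingly. Let $\psi_c$ equal $\theta$ on $Z_1\cup\dots\cup Z_c$ and $\psi$ elsewhere. These are smooth actions $\eta$-close to $\varphi$, with $\psi_0=\psi$ and $\psi_4=\theta$, and $\psi_{c-1}$ and $\psi_c$ agree off $Z_c$. It suffices to conjugate $\psi_{c-1}$ to $\psi_c$ by a small diffeomorphism.

Choose a region $R$ for $\psi_c$ which contains the sets $\overline{O'_a}$ of color $c$ in its interior and lies in the union of the sets $O_a$ of that color. Its components are small. Let $N=\hat R$, and obtain $U$ by attaching a thin invariant open collar to $N$. The components $N_i$ and $U_i$ are small and irreducible. Since $Z_c\subseteq\Int N$, the two actions permute them in the same way. By the choice of colors, every loop in $\partial Z_c$ is null-homotopic in $N$.

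Proposition \ref{simplify} now gives a conjugation, supported in $U$, after which the actions agree off a region $Z'\subseteq U$ whose boundary consists of spheres in $N$. Then $\hat Z'$ is a disjoint union of balls in $N$, and the actions agree off it. Apply Corollary \ref{relboundary} to one ball in each orbit, and extend the conjugacy equivariantly to the other balls and by the identity elsewhere. The total conjugacy preserves each $U_i$ and is the identity outside $U$, so it is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Choose $\eta$ by Proposition \ref{finish}. Then use Proposition \ref{break} to arrange the hypotheses of Proposition \ref{finish} by a small conjugation.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with an observation about any resolution $f:(N,\psi)\to(M,\varphi)$. For every gauge $\eta$, Theorems \ref{cellular} and \ref{moise} give a diffeomorphism $u:N\to M$ with $d(u,f)<\eta\circ f$. Equivariance of $f$ gives
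\[
d(u\psi(g)x,\varphi(g)ux)\leq d(u\psi(g)x,f\psi(g)x)+d(fx,ux)<2\eta(fx).
\]
So $\varphi$ is a uniform limit of the conjugates $u\psi u^{-1}$. Given two resolutions, choose such $u_1,u_2$, and let $k$ be a small conjugacy between the two resulting actions on $M$, as given by Theorem \ref{rigidity}. Then $h=u_2^{-1}ku_1$ proves (ii).

For (i), let $\delta_n\leq2^{-n}\varepsilon$ be a decreasing sequence of gauges such that $\delta_n$ satisfies Theorem \ref{rigidity} for $2^{-n-1}\varepsilon$. By Lemma \ref{dense}, choose smooth actions $\psi_n$ which are $\delta_n$-close to $\varphi$. Choose $2^{-n-1}\varepsilon$-small diffeomorphisms $h_n$ with $h_n\psi_nh_n^{-1}=\psi_{n+1}$. Our conventions on gauges imply that $u_n=h_n\cdots h_1$ converges locally uniformly to an $\varepsilon$-small map $f$. They also imply that the preimages of a compact set under $f$ and all the $u_n$ lie in one compact set. Thus $f$ is proper and surjective. Put $\psi=\psi_1$. Taking the limit in $u_n\psi(g)=\psi_{n+1}(g)u_n$ gives $f\psi(g)=\varphi(g)f$.

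Let $B\subseteq\Int B'$ be closed balls with $y\in\Int B$. For large $n$, the ball $u_n^{-1}(B)$ contains $f^{-1}(y)$ in its interior and lies in $f^{-1}(B')$. So $f^{-1}(y)$ is cellular, and $f$ is a resolution.

Let $V\subseteq M$ be the open set of points with trivial stabilizer. The map $f^{-1}(V)/G\to V/G$ of three-manifolds satisfies the hypothesis of Theorem \ref{cellular}. A sufficiently close homeomorphism lifts to an equivariant homeomorphism $f^{-1}(V)\to V$ close to $f$. Choose it with error tending to zero at the frontier of $V$, and substitute it for $f$ over $V$. The new map is an $\varepsilon$-small resolution which is one-to-one over $V$.

For the relative statement, choose closed invariant neighborhoods $K',K''$ of $K$, with $K'\subseteq\Int K''$ and $\varphi$ smooth on an invariant neighborhood of $K''$. Carry out the construction on $M\setminus K'$, with $\varepsilon\leq\frac12d(\cdot,K')$ and with $\psi_1=\varphi$ on $K''\setminus K'$. Then $\psi$ extends smoothly over $K'$ by $\varphi$, and $f$ extends continuously by the identity. Sufficiently close diffeomorphic approximations to $f$ on $M\setminus K'$ extend by the identity to homeomorphisms of $M$. By Theorem \ref{moise}, we can smooth these relative to an invariant neighborhood of $K$.
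\end{proof}

\begin{proof}[Proof of Corollary \ref{geometric}]
Apply Theorem \ref{linear} to the action $\psi$ of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{components}]
The group $\Homeo(M)$ is locally contractible \cite{EK}. By Theorem \ref{rigidity}, any two smooth actions sufficiently close to $\varphi$ are therefore joined by a path of continuous actions in a prescribed neighborhood of $\varphi$. Concatenating such paths along a rapidly convergent sequence joins $\varphi$ to a smooth action by an arbitrarily small path. Doing this also for an action $\varphi'$ near $\varphi$, and joining the two smooth endpoints, proves local path connectivity.

A diffeomorphism of a closed three-manifold which is topologically isotopic to the identity is smoothly isotopic to it \cite{Cer,Hat}. So all smooth actions sufficiently close to $\varphi$ lie in one component of $\Hom(G,\Diff(M))$. By density of smooth actions, this component is a locally constant function of $\varphi$. This function induces the inverse of the map on $\pi_0$.
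\end{proof}

\begin{thebibliography}{99}
\bibitem{Arm} S.~Armentrout, \emph{Cellular decompositions of 3-manifolds that yield 3-manifolds}, Mem. Amer. Math. Soc. 107 (1971).
\bibitem{Bi52} R.~H.~Bing, \emph{A homeomorphism between the 3-sphere and the sum of two solid horned spheres}, Ann. of Math. 56 (1952), 354--362.
\bibitem{Bi59} R.~H.~Bing, \emph{An alternative proof that 3-manifolds can be triangulated}, Ann. of Math. 69 (1959), 37--65.
\bibitem{Bi64} R.~H.~Bing, \emph{Inequivalent families of periodic homeomorphisms of $E^3$}, Ann. of Math. 80 (1964), 78--93.
\bibitem{Bre} G.~E.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem{Cer} J.~Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.
\bibitem{Cr1} R.~Craggs, \emph{Involutions of the 3-sphere which fix 2-spheres}, Pacific J. Math. 32 (1970), 307--321.
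\bibitem{Cr2} R.~Craggs, \emph{Small ambient isotopies of a 3-manifold which transform one embedding of a polyhedron into another}, Fund. Math. 68 (1970), 225--248.
\bibitem{DL} J.~Dinkelbach and B.~Leeb, \emph{Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds}, Geom. Topol. 13 (2009), 1129--1173.
\bibitem{Edm} A.~L.~Edmonds, \emph{A topological proof of the equivariant Dehn lemma}, Trans. Amer. Math. Soc. 297 (1986), 605--615.
\bibitem{EK} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.
\bibitem{Gif} C.~H.~Giffen, \emph{The generalized Smith conjecture}, Amer. J. Math. 88 (1966), 187--198.
\bibitem{Hat} A.~Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983), 553--607.
\bibitem{JR} W.~Jaco and J.~H.~Rubinstein, \emph{PL equivariant surgery and invariant decompositions of 3-manifolds}, Adv. Math. 73 (1989), 149--191.
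\bibitem{McM} D.~R.~McMillan, Jr., \emph{Compact, acyclic subsets of three-manifolds}, Michigan Math. J. 16 (1969), 129--136.
\bibitem{MY} W.~H.~Meeks III and S.-T.~Yau, \emph{The equivariant Dehn's lemma and loop theorem}, Comment. Math. Helv. 56 (1981), 225--239.
\bibitem{Moi} E.~E.~Moise, \emph{Affine structures in 3-manifolds, V}, Ann. of Math. 56 (1952), 96--114.
\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Examples of transformation groups}, Proc. Amer. Math. Soc. 5 (1954), 460--465.
\bibitem{Ost} P.~A.~Ostrand, \emph{Covering dimension in general spaces}, General Topology Appl. 1 (1971), 209--221.
\bibitem{Pal1} R.~S.~Palais, \emph{Equivalence of nearby differentiable actions of a compact group}, Bull. Amer. Math. Soc. 67 (1961), 362--364.
\bibitem{Pal2} R.~S.~Palais, \emph{On the existence of slices for actions of non-compact Lie groups}, Ann. of Math. 73 (1961), 295--323.
\bibitem{Par} J.~Pardon, \emph{Smoothing finite group actions on three-manifolds}, Duke Math. J. 170 (2021), 1043--1084.
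\bibitem{Qui} F.~Quinn, \emph{Resolutions of homology manifolds, and the topological characterization of manifolds}, Invent. Math. 72 (1983), 267--284.
\bibitem{Sie} L.~C.~Siebenmann, \emph{Approximating cellular maps by homeomorphisms}, Topology 11 (1972), 271--294.
\end{thebibliography}

\end{document}
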